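\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ses}[3]{#1\hookrightarrow #2\twoheadrightarrow #3}
\DeclareMathOperator{\Fin}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lk}{Lk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{namedstyle}{}{\topsep}{\itshape}{}{\bfseries}{.}{ }{#3}
\theoremstyle{namedstyle}
\newtheorem*{named}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Fibre products of hyperbolic groups and a Rips construction with kernel of type $\Fin_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

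\begin{document}
\maketitle

\begin{abstract}
We prove, for every $n\geq 1$, that a group is the quotient of a hyperbolic group by a normal subgroup of type $\Fin_n$ if and only if it is of type $\Fin_{n+1}$. The hyperbolic group can be chosen to be the fundamental group of a compact special cube complex of dimension $n+1$. It follows that no property $\Fin_n$ forces a subdirect product of hyperbolic groups to be tame. We also obtain, for every $n$, subgroups of type $\Fin_n$ in hyperbolic groups which have unsolvable decision problems, or the same profinite completion as the ambient group. The main tool is a probabilistic hyperbolisation of cube complexes which preserves high connectivity of links and uses no arithmetic lattices.
\end{abstract}

\section{Introduction}

This article determines which quotients a hyperbolic group can have if the kernel is required to satisfy a higher finiteness condition. The question comes from the study of subgroups of direct products. We begin by describing this connection, and then state our answer and its consequences.

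\paragraph{Background}
Recall that a group is of type $\Fin_n$ if it has a classifying space with finite $n$-skeleton. In a direct product of free groups or limit groups, these conditions exert strong control over subgroups. A subgroup of type $\Fin_n$ in a product of $n$ such groups is virtually a product itself \cite{BR,BHMS09}. A finitely presented full subdirect product $P$ of non-abelian limit groups $\Gamma_i$ has virtually nilpotent quotients $\Gamma_i/(P\cap\Gamma_i)$ \cite{BHMS13}.

To describe the intermediate cases, Kuckuck \cite{Kuc14} studied the Virtual Surjections Conjecture and formulated the $n$-$(n+1)$-$(n+2)$ Conjecture. The latter concerns two extensions $\ses{N_i}{\Gamma_i}{Q}$, and predicts that their fibre product is of type $\Fin_{n+1}$ if $N_1$ is of type $\Fin_n$, both $\Gamma_i$ are of type $\Fin_{n+1}$ and $Q$ is of type $\Fin_{n+2}$. Cohen and Shusterman \cite{CS} have recently settled these conjectures; see also \cite{Kuc26} for virtually nilpotent $Q$.

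The case $n=1$, the $1$-$2$-$3$ Theorem \cite{BBMS,BHMS13}, is useful largely because there is a rich supply of extensions to apply it to. Rips \cite{Rips} showed that every finitely presented group $Q$ fits into a sequence $\ses NGQ$ with $G$ hyperbolic and $N$ finitely generated. Taking fibre products transfers the properties of $Q$ to a finitely presented subgroup of $G\times G$. This is the source of the undecidability results of \cite{BBMS} and of the solution to Grothendieck's problem in \cite{BG}.

There has been no comparable supply in higher degrees. Rips's group $G$ has cohomological dimension two, so its finitely presented normal subgroups are free or of finite index \cite{Bieri76}. Later versions make $G$ residually finite \cite{Wise}, special \cite{HW} or of large dimension \cite{Arenas}, or give $N$ property (T) \cite{OW,BO}, but they only guarantee that $N$ is finitely generated. Indeed, it is difficult to find any non-hyperbolic subgroups of type $\Fin_n$ in hyperbolic groups. Brady \cite{Brady} found the first finitely presented one. Examples of type $\Fin$ are due to Italiano, Martelli and Migliorini \cite{IMM}. Examples of type $\Fin_n$ but not $\Fin_{n+1}$ are due to Llosa Isenrich, Martelli and Py \cite{LMP} for $n=3$, and to Llosa Isenrich and Py \cite{LP} for all $n$. All of these are kernels of maps to $\Z$, and the last three constructions rest on arithmetic lattices.

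\paragraph{The Main Theorem}
If $G$ is hyperbolic and $N\lhd G$ is of type $\Fin_n$, then $G/N$ is of type $\Fin_{n+1}$ \cite[Theorem 7.2.21]{Geo}. We show that there is no further restriction.

\begin{named}[Theorem \ref{thm:main} (The Higher Rips Construction)]
Let $n\geq1$ and let $Q$ be a group of type $\Fin_{n+1}$. Then there is a short exact sequence
\[\ses NGQ\]
in which $G$ is hyperbolic and $N$ is of type $\Fin_n$. Moreover, $G$ is the fundamental group of a compact, non-positively curved, special cube complex of dimension $n+1$.
\end{named}

In particular $G$ is torsion-free, embeds in a right-angled Artin group and is linear over $\Z$. The dimension $n+1$ cannot be lowered in general (Remark \ref{rem:dim}). The group $G$ depends on $n$, and we do not obtain a kernel of type $\Fin_\infty$.

\paragraph{Results}
The first consequence is that the structure theory for products of limit groups has no analogue for products of special hyperbolic groups, whichever condition $\Fin_n$ is imposed.

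\begin{named}[Corollary \ref{cor:subdirect}]
Let $n\geq 1$, $r\geq2$ and let $Q$ be of type $\Fin_{n+1}$. There are a special hyperbolic group $G$ and a full subdirect product $P\leq G^r$ of type $\Fin_n$ such that the quotient of each factor by its intersection with $P$ is $Q$.
\end{named}

We also find that the hypothesis on $Q$ in the $n$-$(n+1)$-$(n+2)$ Conjecture is needed even for hyperbolic factors (Corollary \ref{cor:sharp}). Next, phenomena previously obtained from fibre products occur inside a single hyperbolic group, and in every degree.

\begin{named}[Corollaries \ref{cor:exotic}, \ref{cor:decision} and \ref{cor:profinite}]
For every $n\geq 1$, each of the following occurs as a subgroup of a special hyperbolic group $G$:
\begin{enumerate}
\item a group of type $\Fin_n$ which is not of type $\FP_{n+1}$;
\item a group of type $\FP_n$ which is not finitely presented;
\item a group of type $\Fin_n$ with unsolvable conjugacy problem and unsolvable membership problem in $G$;
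\item a non-hyperbolic group $N$ of type $\Fin_n$ whose inclusion induces an isomorphism of profinite completions $\widehat N\to\widehat G$.
\end{enumerate}
\end{named}

The first item is the theorem of \cite{LP}, now with a special ambient group. The second was obtained for $n=2$ in \cite{KV}.

\paragraph{Method}
We construct a cube complex whose vertices are labelled by the vertices of a finite model for $Q$, in such a way that from every vertex the label can be pushed in every direction by a highly connected family of edges. Morse theory in the style of Bestvina and Brady \cite{BB} then shows that the kernel is of type $\Fin_n$. The construction has two independent parts.

In Section \ref{sec:model} we build such a complex without regard to hyperbolicity. It is a subcomplex of a product of $n+1$ graphs, and its links are flag because they are defined by orthogonality for a bilinear form.

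In Section \ref{sec:hyp} we show how to remove flats without damaging the links. Each hyperplane is replaced by many copies which cross according to a graph with no large complete bipartite subgraph. We then pass to a finite cover and delete most hyperplanes at random. The cover has size polynomial in the number of copies, and this is small enough for all flats to disappear while all links remain highly connected. The graph we use is a linear version of the random algebraic graphs of \cite{Bukh}. Random choices were combined with cubical Morse theory in \cite{JNW}, for a different purpose.

\section{Coloured cube complexes}\label{sec:colour}

We first fix some terminology. Links of vertices are always simplicial complexes, so a cube complex is non-positively curved if its links are flag. The edges at a vertex are the vertices of its link, and two of them \emph{commute} if they are adjacent there. A subcomplex is \emph{locally convex} if its links are full subcomplexes of the ambient links. A map is \emph{combinatorial} if it sends each cube isomorphically onto a cube.

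For a finite simple graph $\Gamma$, we write $W_\Gamma$ for the right-angled Coxeter group in which adjacent vertices commute. For a set $A$ of vertices, $W_A$ is the subgroup it generates.

\begin{defn}
Let $X$ be a non-positively curved cube complex with no edge that is a loop. A \emph{$\Gamma$-colouring} of $X$ assigns a vertex of $\Gamma$ to each edge, so that
\begin{enumerate}
\item opposite edges of a square have the same colour;
\item distinct edges at a vertex have distinct colours;
\item two edges at a vertex commute if and only if their colours are adjacent.
\end{enumerate}
We call $X$ \emph{coloured} if it is equipped with a $\Gamma$-colouring for some $\Gamma$.
\end{defn}

Covers and locally convex subcomplexes inherit colourings. In a coloured complex no hyperplane self-intersects or self-osculates, and no two inter-osculate. So it is special in the sense of Haglund and Wise \cite{HW}. Reading colours along paths gives a local isometry from the universal cover of each component to the Davis complex of $W_\Gamma$, which is then an embedding with convex image. In particular, combinatorial geodesics in the universal cover spell reduced words in $W_\Gamma$.

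The following lemma lets us find colourings one direction at a time. Its proof is a form of the canonical completion of \cite{HW}, close to the description in \cite{Shepherd}.

\begin{lemma}\label{lem:colour}
Let $Z$ be a compact coloured complex and $\Theta$ a finite graph without loops. For each edge $e$ of $\Theta$ let $Z_e\subset Z$ be a locally convex subcomplex, and put
\[Z'=(\Theta^{(0)}\times Z)\cup\bigcup_e (e\times Z_e)\subset\Theta\times Z.\]
Then there is a finite cover $\widehat Z\to Z$ such that the preimage of $Z'$ in $\Theta\times\widehat Z$ can be coloured.
\end{lemma}

\begin{proof}
The links of $Z'$ are obtained from those of $Z$ by coning off full subcomplexes, so they are flag.

Let $\Gamma$ be the colour graph of $Z$. For $s\in\Gamma$, let $\iota_s$ be the involution of $Z_e^{(0)}$ which moves a vertex along the $s$-coloured edge of $Z_e$ at that vertex, and fixes it if there is no such edge. Suppose that $s$ and $t$ are adjacent. By local convexity, $Z_e$ has an $s$-edge at $a$ if and only if it has one at $\iota_t a$, and $\iota_s$ commutes with $\iota_t$. So the $\iota_s$ define a homomorphism from $W_\Gamma$ to $\Pi=\prod_e\Sym(Z_e^{(0)})$.

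Let $\widehat Z$ be the cover with vertex set $Z^{(0)}\times\Pi$ in which an $s$-edge from $z$ to $z'$ lifts to an edge from $(z,g)$ to $(z',\iota_sg)$. Give this edge, and its copies over the vertices of $\Theta$, the colour $(s,I)$, where
\[I=\{(e,a)\mid a\in Z_e^{(0)}\text{ and $Z_e$ has an $s$-edge at }g_ea\}.\]
The set $I$ is the same at both ends of the edge, and by the previous paragraph it is the same on opposite sides of a square. For $z\in Z_e^{(0)}$, give the edge $e\times(z,g)$ the colour $(e,g_e^{-1}z)$. This does not change as $z$ moves along an edge of $Z_e$.

Declare $(s,I)$ adjacent to $(t,J)$ if $s$ and $t$ are adjacent in $\Gamma$, and adjacent to $(e,a)$ if $(e,a)\in I$. There are no other adjacencies. At a vertex over $(z,g)$, the edges coloured $(s,I)$ and $(e,g_e^{-1}z)$ commute exactly when the $s$-edge at $z$ lies in $Z_e$, that is, when $(e,g_e^{-1}z)\in I$. The remaining conditions are clear.
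\end{proof}

\section{Removing flats}\label{sec:hyp}

The goal of this section is the following theorem. Its last condition is what will keep links highly connected. The exceptional edges serve only to secure the second condition.

\begin{thm}\label{thm:hyp}
Let $X$ be a compact connected coloured complex with at least one edge, and let $K\geq1$. There are a compact connected coloured complex $Y$, a combinatorial map $f:Y\to X$ and a division of the edges of $Y$ into \emph{ordinary} and \emph{exceptional} ones, with the following properties.
\begin{enumerate}
\item The group $\pi_1(Y)$ is hyperbolic.
\item The map $f_*:\pi_1(Y)\to\pi_1(X)$ is onto.
\item No two exceptional edges commute.
\item Let $S$ be a set of at most $K$ edges at a vertex $y$, at most one of them exceptional. Let $e$ be an edge at $f(y)$ which commutes with every edge of $f(S)$. Then some ordinary edge at $y$ maps to $e$ and commutes with every edge of $S$.
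\end{enumerate}
\end{thm}

Let $\Gamma$ be the colour graph of $X$, and set
\[\delta=K+2,\qquad L=2\delta+1,\qquad D=(\delta+1)L,\qquad \mu=\delta L+1.\]
Throughout this section $q$ is a large prime and $\FF$ is the field with $q^\mu$ elements. Implied constants do not depend on $q$.

\subsection{A graph without large bipartite subgraphs}

Choose a non-empty finite family of edge loops $\gamma_i$ at a vertex $x_0$ which generates $\pi_1(X,x_0)$. By inserting backtracks, arrange that each has at least $L+1$ edges. Introduce one \emph{exceptional letter} for each position in each loop, with the colour of the edge in that position. Let $E$ be the set of these letters, and let $w_i$ be the word in $E$ corresponding to $\gamma_i$.

The \emph{ordinary letters} are the triples $(s,\varepsilon,j)$ with $s\in\Gamma$, $\varepsilon\in E$ and $1\leq j\leq q^\delta$. Such a letter has \emph{colour} $s$ and \emph{class} $\varepsilon$. To each ordinary letter $a$ we assign a vector $u_a\in\Fq^D$. Define a graph $\Lambda$ on the set of all letters as follows.
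\begin{itemize}
\item Ordinary letters $a,b$ are adjacent if their colours are adjacent and $u_a\cdot u_b=0$.
\item An exceptional letter $\varepsilon$ is adjacent to those ordinary letters of class $\varepsilon$ whose colour is adjacent to its own.
\item No two exceptional letters are adjacent.
\end{itemize}
Call a set of letters \emph{small} if it contains at most $L-1$ ordinary letters and at most one exceptional letter.

\begin{lemma}\label{lem:graph}
For all large $q$ the vectors $u_a$ can be chosen so that the following hold.
\begin{enumerate}
\item If $A$ and $A'$ are non-empty sets of letters and every letter of $A$ is adjacent to every letter of $A'$, then $A$ or $A'$ is small.
\item Let $S$ be a set of at most $K$ letters, at most one of them exceptional, and let $s$ be a colour adjacent to all their colours. Then at least $q^2/2$ ordinary letters of colour $s$ are adjacent to every letter of $S$.
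\end{enumerate}
\end{lemma}

\begin{proof}
Choose the vectors independently and uniformly. There are $O(q^\delta)$ of them, so the probability that some $L$ of them are linearly dependent is $O(q^{\delta L+L-1-D})=O(q^{-1})$. Given $L$ independent vectors, $L$ further vectors are all orthogonal to them with probability $q^{-L^2}$. Since $2\delta L-L^2<0$, with probability tending to $1$ no two sets of $L$ ordinary letters are completely joined. No letter is adjacent to two exceptional letters, so the first statement follows.

For the second, let $\varepsilon$ be the exceptional letter of $S$, or any exceptional letter if $S$ has none. The $q^\delta$ letters $(s,\varepsilon,j)$ do not lie in $S$. Given the vectors of $S$, they are adjacent to all of $S$ independently, each with probability at least $q^{-K}$. By the Chernoff bound, fewer than $q^2/2$ of them are with probability at most $\exp(-q^2/8)$. The number of pairs $(S,s)$ is polynomial in $q$.
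\end{proof}

Fix such a choice of vectors.

\subsection{A finite quotient of polynomial size}

It is essential in the next lemma that $C$ does not depend on $R$.

\begin{lemma}\label{lem:quotient}
There is an integer $C$ with the following property. For every $R\geq1$ and all sufficiently large $q$, there is a homomorphism $\rho:W_\Lambda\to\Sigma$ to a group of order at most $q^C$ such that
\begin{enumerate}
\item $\rho(w_i)=1$ for all $i$;
\item $\rho(w)\neq1$ whenever $A$ is small and $w\in W_A$ is a non-trivial element of length at most $2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe $\Lambda$ by a matrix of bounded rank. Put $u_\varepsilon=0$ for $\varepsilon\in E$. Let $\nu(a,b)=0$ if $a$ and $b$ would be adjacent were their vectors orthogonal, and let $\nu(a,b)=1$ otherwise. Choose $\theta\in\FF\setminus\Fq$ and set
\[c(a,b)=u_a\cdot u_b+\theta\,\nu(a,b).\]
Then $c(a,b)=0$ if and only if $a$ and $b$ are adjacent. In particular $c(a,a)\neq0$. Ordinary letters of the same colour and class give equal rows of $\nu$, so $c$ has rank at most $r=D+(|\Gamma|+1)|E|$. Write $c(a,b)=\phi_a(v_b)$ with $v_b\in\FF^r$ and $\phi_a\in(\FF^r)^*$.

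Choose $y_a\in\FF^L$ and $\psi_a\in(\FF^L)^*$ independently and uniformly. With probability tending to $1$, all $\psi_a(y_a)$ are non-zero. In that case put $\alpha_a=v_a\otimes y_a$ and define reflections of $\FF^r\otimes\FF^L$ by
\[\rho_0(a)\,\xi=\xi-\frac{2\,(\phi_a\otimes\psi_a)(\xi)}{c(a,a)\,\psi_a(y_a)}\;\alpha_a.\]
These commute for adjacent letters, so they define $\rho_0:W_\Lambda\to\GL_{rL}(\FF)$.

Let $A$ be small, so that $|A|\leq L$, and let $w\in W_A$ be non-trivial of length at most $2R$. After clearing denominators, the entries of $\rho_0(w)-1$ are polynomials of degree at most $4R$ in the coordinates of the $y_a$ and $\psi_a$. We claim that one of them is non-zero.

To see this, specialise the $y_a$ with $a\in A$ to linearly independent vectors. Then the $\alpha_a$ with $a\in A$ are linearly independent as well. Choose the $\psi_a$ so that, for $a,b\in A$, the number $c(a,b)\psi_a(y_b)$ equals $2$ if $a=b$ and $-2$ if $a,b$ are distinct and non-adjacent. It equals $0$ if they are adjacent. The action of $W_A$ on the span of the $\alpha_a$ is now the reduction modulo $q$ of its Tits representation. That representation is integral and faithful \cite{Davis}, and the matrix of $w$ has entries of size at most $3^{2R}$. So for large $q$ this matrix is not the identity modulo $q$, which proves the claim.

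By the Schwartz--Zippel lemma, the probability that $\rho_0$ is defined and $\rho_0(w)=1$ is at most $4R\,q^{-\mu}$. For fixed $R$ there are $O(q^{\delta L})$ pairs $(A,w)$, and $\mu>\delta L$. Hence we can choose $\rho_0$ to satisfy the second condition.

To obtain the first condition, let $\varepsilon\neq\varepsilon'$ be letters of the same word $w_i$. Define an endomorphism $\eta_{\varepsilon,\varepsilon'}$ of $W_\Lambda$ as follows. It sends both $\varepsilon$ and $\varepsilon'$ to $\varepsilon$. It kills the other exceptional letters and the ordinary letters of class $\varepsilon'$, and it fixes the remaining ordinary letters. This respects the defining relations, because all neighbours of $\varepsilon'$ are killed. It also kills every word $w_j$. Let $\rho$ be the product of the maps $\rho_0\circ\eta_{\varepsilon,\varepsilon'}$ over all such pairs. Its target has order at most $q^C$, where $C=\mu r^2L^2|E|^2$.

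Finally let $A$ be small, and let $\varepsilon$ be its exceptional letter, or any exceptional letter if it has none. The word containing $\varepsilon$ has at least $L$ other letters. One of them, say $\varepsilon'$, is not the class of any letter in $A$. Then $\eta_{\varepsilon,\varepsilon'}$ is the identity on $W_A$, so $\rho$ inherits the second condition from $\rho_0$.
\end{proof}

\subsection{Deleting hyperplanes at random}

We use the following criterion; see \cite[Theorem 3.1]{Genevois}. A CAT(0) cube complex is hyperbolic in its combinatorial metric if, for some $R$, it contains no combinatorially isometric copy of the square grid $[0,R]^2$.

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Take $R=2(C+\delta L+1)$, let $q$ be large, and let $\rho$ be given by Lemma \ref{lem:quotient}.

Form a complex $\overline Y$ with the same vertices as $X$. It has one copy of a cube of $X$ for each choice of pairwise adjacent letters, one of each colour occurring in that cube. The link of $x$ in $\overline Y$ is the flag complex on those letters whose colours occur at $x$. So $\overline Y$ is $\Lambda$-coloured, and it maps combinatorially to $X$. Call an edge ordinary or exceptional according to its letter.

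Let $\widehat Y$ be the cover of $\overline Y$ with vertex set $X^{(0)}\times\Sigma$ in which an edge from $x$ to $x'$ with letter $a$ lifts to an edge from $(x,g)$ to $(x',g\rho(a))$. The \emph{tag} of this edge is $g\rho(a)g^{-1}$. It can be computed at either end, and opposite edges of a square have the same tag.

Choose $O\subset\Sigma$ by including each element independently with probability $1/q$. Call an edge \emph{open} if it is exceptional or its tag lies in $O$. Openness is constant along hyperplanes, so the cubes all of whose edges are open form a locally convex subcomplex. Let $Y$ be its component containing $(x_0,1)$, and let $f$ be the map to $X$.

The third property is immediate. Since $\rho(w_i)=1$, the loop $\gamma_i$ lifts to a loop of exceptional edges at $(x_0,1)$. This gives the second property.

Consider an instance $(y,S,e)$ of the fourth property in $\widehat Y$. By Lemma \ref{lem:graph}, at least $q^2/2$ ordinary edges at $y$ map to $e$ and commute with $S$. Their tags are distinct, because any two ordinary letters form a small set. So the probability that none of them is open is at most $\exp(-q/2)$. The number of instances is polynomial in $q$, so the fourth property holds with probability tending to $1$.

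Next consider a path in $\widehat Y$ which starts at $(x,g)$ and spells a reduced word $a_1\cdots a_R$ in a small set $A$. Its tags are $g\rho(t_i)g^{-1}$, where
\[t_i=a_1\cdots a_{i-1}\,a_i\,a_{i-1}\cdots a_1.\]
The reflections $t_i$ are distinct because the word is reduced. For $i\neq j$, the product $t_it_j$ is conjugate to an element of $W_A$ of length at most $2R$. So the tags are distinct. No two consecutive letters are exceptional, so the path is open with probability at most $q^{-R/2}$. There are $O(q^{C+\delta L})$ such paths. By the choice of $R$, with probability tending to $1$ none of them is open.

Fix $O$ for which both of these events occur. Suppose that the universal cover of $Y$ contains an isometric grid $[0,R]^2$. Two adjacent sides of the grid spell reduced words of length $R$, with sets of letters $A$ and $A'$, say. Every letter of $A$ is adjacent to every letter of $A'$, so one of these sets is small by Lemma \ref{lem:graph}. The corresponding side projects to an open path of the kind just excluded. So there is no such grid, and $\pi_1(Y)$ is hyperbolic.
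\end{proof}

\section{Moving a point through a generic graph}\label{sec:model}

We now construct the complex to which Theorem \ref{thm:hyp} will be applied. Fix $n\geq1$ and a group $Q$ of type $\Fin_{n+1}$, and put $\ell=n+1$. Choose a finite flag simplicial complex $B$ with $\pi_1(B)=Q$ whose universal cover $\widetilde B$ is $n$-connected. Such a complex is obtained from the $(n+1)$-skeleton of a classifying space by passing to a homotopy equivalent simplicial complex and subdividing.

\subsection{The graph}

\begin{lemma}\label{lem:generic}
There are a finite simple graph $\cG$ with vertex set $V$ and a map $\beta:V\to B^{(0)}$ with the following properties.
\begin{enumerate}
\item Adjacent vertices have equal or adjacent images.
\item Let $b\in B^{(0)}$, and let $U,U'\subset V$ be disjoint with $|U|+|U'|\leq(\ell+1)^2$. Suppose that every element of $\beta(U)$ is equal or adjacent to $b$. Then some $z\notin U\cup U'$ with $\beta(z)=b$ is adjacent to all of $U$ and to none of $U'$.
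\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=B^{(0)}\times\{1,\dots,M\}$ and let $\beta$ be the projection. Join each pair permitted by the first condition independently with probability $1/2$. Each instance of the second condition fails with probability exponentially small in $M$, and the number of instances is polynomial in $M$.
\end{proof}

We call the elements of $V$ \emph{points}, and $\beta(x)$ the \emph{label} of $x$. The second condition shows that the points with a given label span a non-empty connected subgraph, and that every edge of $B$ is the image of an edge. Hence $\cG$ is connected and $\beta_*:\pi_1(\cG)\to Q$ is onto.

Define a symmetric bilinear form on the free abelian group with basis $V$ by
\[\langle x,y\rangle=\begin{cases}1&\text{if $x$ and $y$ are equal or adjacent,}\\0&\text{otherwise.}\end{cases}\]
Thus $\langle x-y,x-y\rangle=0$ if and only if $x$ and $y$ are equal or adjacent.

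\subsection{The complex}

Let $\Theta_1$ be the complete graph on $V$. For $2\leq k\leq\ell$ let $\Theta_k$ be the following graph with vertex set $\Sym(V)$. For each permutation $\pi$ and each ordered pair of distinct points $x,y$, it has an oriented edge $(\pi;x,y)$ from $\pi$ to $(x\,y)\pi$, whose reverse is $((x\,y)\pi;y,x)$. None of these graphs has loops. An edge of $\Theta_1\times\dots\times\Theta_\ell$ in the direction of $\Theta_k$ has \emph{level} $k$.

At a vertex $\omega=(v,\pi_2,\dots,\pi_\ell)$ of the product, put $g_k=\pi_\ell\cdots\pi_{k+1}$, so that $g_\ell=1$. The \emph{point} of $\omega$ is $p=p(\omega)=g_1v$. Each edge at $\omega$ has an \emph{arrow}, which is an ordered pair of distinct points:
\begin{itemize}
\item the edge from $v$ to $v'$ of level $1$ has the arrow $g_1v\to g_1v'$;
\item the edge $(\pi_k;x,y)$ of level $k\geq2$ has the arrow $g_kx\to g_ky$.
\end{itemize}
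An arrow $x\to y$ has \emph{source} $x$, \emph{target} $y$ and \emph{root} $x-y$. At every level, every arrow with source $p$ occurs at $\omega$.

Crossing an edge of level $k$ with arrow $x\to y$ replaces $g_j$ by $(x\,y)g_j$ for $j<k$, and does not change the other $g_j$. This gives the following \emph{transport rule} for the point and the arrows of a cube containing that edge:
\begin{quote}
The transposition $(x\,y)$ is applied to the point and to the arrows of lower level. The arrow of level $k$ is reversed. The arrows of higher level are unchanged.
\end{quote}

Consider the following conditions on a set of edges at $\omega$ of distinct levels.
\begin{enumerate}
\item[(A1)] Their roots are orthogonal to each other and to themselves.
\item[(A2)] The target of each arrow is neither the source nor the target of an arrow of lower level.
\item[(A3)] Every root is orthogonal to $p$, and no target is equal to $p$.
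\end{enumerate}

\begin{lemma}\label{lem:corner}
If \textup{(A1)} and \textup{(A2)} hold at one corner of a cube, then they hold at every corner. The same is true of \textup{(A1)}, \textup{(A2)} and \textup{(A3)} together.
\end{lemma}

\begin{proof}
Cross an edge of the cube, of level $k$ and with arrow $x\to y$. The transposition $(x\,y)$ changes any vector by a multiple of $x-y$. So the span of the roots is preserved, and $p$ changes by an element of this span. This deals with the orthogonality conditions.

It remains to check that the target at each level $j$ avoids the ends of the lower arrows and, in the second case, the point. For $j<k$, all the points involved are moved by the same permutation. For $j=k$, the points to be avoided were different from $y$, so their images under $(x\,y)$ are different from the new target $x$. For $j>k$, the set of points to be avoided contains $x$ and $y$, so it does not grow, and the target is unchanged.
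\end{proof}

Let $X\subset\Theta_1\times\dots\times\Theta_\ell$ be the subcomplex of cubes satisfying (A1), (A2) and (A3). Each condition concerns at most two edges at a time. So the links of $X$ are flag, and $X$ is non-positively curved.

Let $\sigma$ be a simplex of the link of $\omega$ in $X$. For $T\subset\sigma$, let $p_T$ be the point of the vertex reached by crossing the edges of $T$. Let $P(\sigma)$ be the set of all $p_T$.

\begin{lemma}\label{lem:points}
With this notation the following hold.
\begin{enumerate}
\item To compute $p_T$, start at $p$ and run through the arrows of $T$ in increasing order of level, moving to the target whenever the current point is the source. This process never returns to $p$ after leaving it.
\item The points of $P(\sigma)$ are pairwise adjacent in $\cG$.
\item For each arrow of $\sigma$, the source lies in $P(\sigma)$ if and only if the target does.
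\end{enumerate}
\end{lemma}

\begin{proof}
By the transport rule, $p_T$ is obtained by applying the transpositions of $T$ to $p$ in increasing order of level. When an arrow is reached, the current point is $p$ or the target of a lower arrow, so it is not the target of this one. No target equals $p$. This proves the first statement.

The difference of two points of $P(\sigma)$ lies in the span of the roots, so it is orthogonal to itself. This proves the second.

For the third, let $a$ be an arrow $x\to y$ of $\sigma$. If $x\in P(\sigma)$, then $x$ is $p$ or the target of another arrow, which has lower level by (A2). So $x=p_T$ for a set $T$ of arrows lower than $a$, and $y=p_{T\cup\{a\}}$. Conversely, $y$ is neither $p$ nor the target of another arrow. So it can only be reached along $a$, from $x$.
\end{proof}

Give each vertex $\omega$ of $X$ the label $\beta(p(\omega))$. Since $B$ is flag, the labels on any cube span a simplex of $B$. Reading labels along edge paths therefore defines a homomorphism from the fundamental group of each component of $X$ to $Q$.

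\begin{prop}\label{prop:cover}
Some component of $X$ has a finite connected coloured cover $\widehat X$ for which $\pi_1(\widehat X)\to Q$ is onto.
\end{prop}

\begin{proof}
The arrow of an edge of level $k$ does not depend on the coordinates of lower level. So (A1) and (A2) define a subcomplex $Z_k\subset\Theta_k\times\dots\times\Theta_\ell$ for each $k$. Let $Z_{\ell+1}$ be a single vertex. For an edge $e$ of $\Theta_k$, the cubes $c$ with $e\times c\subset Z_k$ form a subcomplex of $Z_{k+1}$. It is locally convex, again because the conditions concern at most two edges at a time. Thus $Z_k$ is built from $Z_{k+1}$ as in Lemma \ref{lem:colour}, and the same holds after pulling back along any cover of $Z_{k+1}$.

By downward induction, each $Z_k$ has a finite coloured cover which is pulled back from a cover of $Z_{k+1}$. As $X$ is locally convex in $Z_1$, we obtain a finite coloured cover of $X$ pulled back from $Z_2$.

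Fix $\pi_2,\dots,\pi_\ell$. The part of $X$ with these coordinates is a graph, which $p$ maps isomorphically onto $\cG$. It lies over a single vertex of $Z_2$, so it lifts to our cover. Let $\widehat X$ be a component containing a lift. Since $\pi_1(\cG)\to Q$ is onto, so is $\pi_1(\widehat X)\to Q$.
\end{proof}

\section{Finiteness properties of the kernel}\label{sec:kernel}

Apply Theorem \ref{thm:hyp} to $\widehat X$ with $K=\ell^2+\ell$. We obtain a compact connected coloured complex $Y$ of dimension at most $\ell$, whose fundamental group $G$ is hyperbolic and maps onto $Q$. Let $N$ be the kernel. Through the map to $X$, each vertex of $Y$ has a point and a label, and each edge at a vertex has a level and an arrow. Lemma \ref{lem:points} holds for the cubes of $Y$. The vertices of any cube of $Y$ are distinct, because this is so in $X$.

\subsection{Descending links}

We use the nerve theorem in the following form \cite[Theorem 10.6]{Bjorner}. Let a finite complex be covered by subcomplexes such that every non-empty intersection of $r$ of them is $(k-r+1)$-connected. Then the complex is $k$-connected if and only if the nerve is.

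\begin{lemma}\label{lem:partite}
Let $\Delta$ be a finite flag complex whose vertices are divided into $j\geq1$ types, with no edge joining two vertices of the same type. Suppose that for each type, every set of at most $j^2$ vertices of other types has a common neighbour of that type. Then $\Delta$ is $(j-2)$-connected.
\end{lemma}

\begin{proof}
If $j=1$, the hypothesis says that $\Delta$ is non-empty. Let $j\geq2$ and fix a type. The closed stars of the vertices of this type are contractible, and they cover $\Delta$. For $2\leq r\leq j$, an intersection of $r$ of these stars satisfies the hypothesis with $j-1$ types, since $(j-1)^2+j\leq j^2$. By induction it is $(j-3)$-connected, and in particular non-empty. So the nerve contains the full $(j-1)$-skeleton on its vertex set, and the nerve theorem applies with $k=j-2$.
\end{proof}

Fix a simplex $\tau$ of $B$ and a vertex $b$ of $\tau$. Order $V$ so that the points labelled $b$ come first. Order the vertices of $Y$ according to their points, breaking ties arbitrarily. Let $y$ be a vertex whose label lies in $\tau$ and is not $b$. Its \emph{descending link} $D\subset\Lk(y)$ consists of the simplices $\sigma$ such that all vertices other than $y$ of the cube spanned by $\sigma$ have labels in $\tau$ and precede $y$.

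\begin{prop}\label{prop:links}
The complex $D$ is $(\ell-2)$-connected.
\end{prop}

\begin{proof}
Write $p=p(y)$. Call a point \emph{low} if it precedes $p$ and its label lies in $\tau$. Every point labelled $b$ is low. A vertex of $Y$ whose point is not $p$ has label in $\tau$ and precedes $y$ if and only if its point is low.

A \emph{push} is an ordinary edge at $y$ whose arrow is $p\to z$ with $\beta(z)=b$. Let $\sigma$ be a simplex of $D$, possibly empty, which contains no push. Let $\Delta_\sigma$ be the complex of those sets $\kappa$ of pushes for which $\sigma\cup\kappa$ is a simplex of $D$. We show that $\Delta_\sigma$ is $(\ell-|\sigma|-2)$-connected. There is nothing to prove if $|\sigma|=\ell$. Otherwise we apply Lemma \ref{lem:partite}, taking as types the levels not used by $\sigma$.

\smallskip
\emph{The complex $\Delta_\sigma$ is flag.} Let $\kappa$ be a set of pairwise commuting vertices of $\Delta_\sigma$. Then $\sigma\cup\kappa$ is a simplex of $\Lk(y)$. Let $T\subset\sigma\cup\kappa$ contain a push, and let $c$ be its push of lowest level. In the computation of $p_T$ from Lemma \ref{lem:points}, the current point differs from $p$ once $c$ has been passed, so later pushes have no effect. Hence $p_T=p_{(T\cap\sigma)\cup\{c\}}$, and this point is not $p$. It is low because $\sigma\cup\{c\}$ lies in $D$. So $\sigma\cup\kappa$ lies in $D$.

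\smallskip
\emph{Common neighbours exist.} Let $k$ be a level not used by $\sigma$, and let $c_1,\dots,c_m$ be vertices of $\Delta_\sigma$ of other levels, with $m\leq\ell^2$. Put
\[U=P(\sigma)\cup\bigcup_i P(\sigma\cup\{c_i\}),\]
and let $U'$ be the set of sources and targets of arrows of $\sigma$ which are not in $U$. Then $\beta(U)\subset\tau$ and $|U|+|U'|\leq1+2\ell+\ell^2$. By Lemma \ref{lem:generic}, there is a point $z\notin U\cup U'$ with label $b$ which is adjacent to all of $U$ and to none of $U'$.

Consider the edge $e$ of level $k$ with arrow $p\to z$ at the image of $y$. It lies in $X$, since $z$ is adjacent to $p$. Let $a$ be an edge of $S=\sigma\cup\{c_1,\dots,c_m\}$. By Lemma \ref{lem:points}, the two ends of its arrow lie either both in $U$ or both in $U'$. So its root is orthogonal to $z$, and by (A3) also to $p$. The point $z$ is not an end of this arrow, and the target of this arrow is not $p$. Thus (A1) and (A2) hold for $e$ together with the image of $a$, and these two edges commute. The same is then true in $\widehat X$.

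The set $S$ has at most $K$ elements. At most one of them is exceptional, because $\sigma$ is a simplex and pushes are ordinary. So Theorem \ref{thm:hyp} provides an ordinary edge $c$ at $y$ which lies over $e$ and commutes with all of $S$. This edge is a push.

It remains to see that $\sigma\cup\{c\}$ lies in $D$. Let $T\subset\sigma$. If the current point is $p$ when $c$ is reached, then $p_{T\cup\{c\}}=z$, as $z$ is not the source of any arrow of $\sigma$. Otherwise $p_{T\cup\{c\}}=p_T\neq p$. In both cases the point is low. So $c$ is a vertex of $\Delta_\sigma$ of level $k$ adjacent to all the $c_i$, as required.

\smallskip
We finish with a standard link argument, as in \cite{HV}. Let $D_j\subset D$ consist of the simplices with at most $j$ vertices which are not pushes. Then $D_0=\Delta_\emptyset$ is $(\ell-2)$-connected. For $j\geq1$, the complex $D_j$ is obtained from $D_{j-1}$ by attaching the contractible complexes $\sigma*\Delta_\sigma$ along $\partial\sigma*\Delta_\sigma$, where $|\sigma|=j$. This join of a $(j-2)$-sphere with an $(\ell-j-2)$-connected complex is $(\ell-3)$-connected. So each $D_j$ is $(\ell-2)$-connected, and $D=D_\ell$.
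\end{proof}

\subsection{From links to the kernel}

Let $\widetilde Y$ be the universal cover of $Y$. The labels lift to a map $h:\widetilde Y^{(0)}\to\widetilde B^{(0)}$ which is equivariant with respect to $G\to Q$ and sends the vertices of each cube into a simplex. For a simplex $\tau$ of $\widetilde B$, let $\widetilde Y_\tau$ be the union of the cubes whose vertices are all sent into $\tau$.

\begin{lemma}\label{lem:pairs}
If $b$ is a vertex of $\tau$, then the pair $(\widetilde Y_\tau,\widetilde Y_b)$ is $n$-connected.
\end{lemma}

\begin{proof}
Order the vertices of $Y$ as above, using the images of $\tau$ and $b$ in $B$. Build $\widetilde Y_\tau$ from $\widetilde Y_b$ by adding the remaining vertices in the order of their images in $Y$, and add each cube as soon as all its vertices are present. Two vertices with the same image never lie in a common cube. So, as in \cite{BB}, each step cones off copies of a descending link. These links are $(n-1)$-connected by Proposition \ref{prop:links}.
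\end{proof}

\begin{prop}\label{prop:fibre}
For every vertex $b$ of $\widetilde B$, the complex $\widetilde Y_b$ is $(n-1)$-connected.
\end{prop}

\begin{proof}
The complexes $\widetilde Y_\tau$ form a diagram over the face poset of $\widetilde B$. For each cube of $\widetilde Y$, the simplices $\tau$ such that $\widetilde Y_\tau$ contains it are those containing one particular simplex. So the homotopy colimit of the diagram is homotopy equivalent to $\widetilde Y$, and hence is contractible.

Apply a functorial Postnikov truncation $\mathsf P$ which retains the homotopy groups in degrees at most $n-1$. Let $H$ be the homotopy colimit of the spaces $\mathsf P\widetilde Y_\tau$. The maps $\widetilde Y_\tau\to\mathsf P\widetilde Y_\tau$ are $n$-connected, and homotopy colimits preserve the connectivity of maps. So $H$ is $n$-connected.

By Lemma \ref{lem:pairs}, all maps in the truncated diagram are weak equivalences. The lemma underlying Quillen's Theorem B \cite[\S1]{Quillen} says that, for such a diagram, each of its spaces is the homotopy fibre of the projection from the homotopy colimit to the nerve. Thus $\mathsf P\widetilde Y_b$ is the homotopy fibre of a map $H\to\widetilde B$ between $n$-connected spaces. It is therefore $(n-1)$-connected, and so is $\widetilde Y_b$.
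\end{proof}

\begin{thm}[The Higher Rips Construction]\label{thm:main}
Let $n\geq1$ and let $Q$ be of type $\Fin_{n+1}$. There is a short exact sequence $\ses NGQ$ in which $N$ is of type $\Fin_n$ and $G$ is a hyperbolic group which is the fundamental group of a compact, non-positively curved, special cube complex of dimension $n+1$.
\end{thm}

\begin{proof}
Take $Y$, $G$ and $N$ as above. The group $N$ acts freely on $\widetilde Y_b$. Since $Q$ acts freely on $\widetilde B$, two cubes of $\widetilde Y_b$ in the same $G$-orbit lie in the same $N$-orbit. So the action is cocompact, and $N$ is of type $\Fin_n$ by Proposition \ref{prop:fibre}.

The complex $Y$ is coloured and hence special. Its hyperplanes are also two-sided, because it maps combinatorially to a product of graphs. Its dimension is at most $\ell$. The product of graphs has an $\ell$-cube at each vertex whose arrows are $p\to z_1,\dots,p\to z_\ell$, with the $z_i$ distinct, adjacent to each other and adjacent to $p$, by Lemma \ref{lem:generic}. This cube lies in $X$, and it lifts to $Y$ by repeated use of the fourth property in Theorem \ref{thm:hyp}. So the dimension is $\ell=n+1$.
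\end{proof}

\begin{remark}\label{rem:dim}
Suppose that $G$ is hyperbolic of cohomological dimension at most $n$ and that $N\lhd G$ is of type $\Fin_n$. Then $N$ is of type $\FP_\infty$, and hence so is $G/N$ \cite[Proposition 2.7]{BieriBook}. The dimension in Theorem \ref{thm:main} is therefore optimal whenever $Q$ is not of type $\FP_\infty$.
\end{remark}

\section{Subdirect products and other consequences}\label{sec:apps}

We now feed particular groups $Q$ into Theorem \ref{thm:main}. The deductions follow the familiar pattern for Rips's construction. A \emph{special hyperbolic group} means a hyperbolic group which is the fundamental group of a compact, non-positively curved, special cube complex.

\subsection{Fibre products}

Recall that a subgroup of a direct product is a \emph{full subdirect product} if it maps onto each factor and meets each factor non-trivially.

\begin{cor}\label{cor:subdirect}
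Let $n\geq1$, $r\geq2$ and let $Q$ be of type $\Fin_{n+1}$. There are a special hyperbolic group $G$ and a full subdirect product $P\leq G^r$ of type $\Fin_n$ such that the quotient of each factor by its intersection with $P$ is $Q$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $Q\times\Z$ and compose with the projection to $Q$. The kernel $N$ of the resulting map $G\to Q$ is non-trivial and of type $\Fin_n$. Let $P$ consist of the tuples whose entries all have the same image in $Q$. It meets each factor in $N$, and $P\cong N^{r-1}\rtimes G$ is of type $\Fin_n$.
\end{proof}

If $Q$ is infinite, then the projection of $P$ to any pair of factors has infinite index. So for special hyperbolic factors, no property $\Fin_n$ implies virtual surjection even to pairs.

For the next two results, let $Q_n$ be the Stallings--Bieri group of type $\Fin_{n+1}$ for which $H_{n+2}(Q_n,\Z)$ is not finitely generated \cite{BieriBook}.

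\begin{cor}\label{cor:sharp}
For every $n\geq1$ there is a sequence $\ses NGQ$, with $G$ special hyperbolic, $N$ of type $\Fin_n$ and $Q$ of type $\Fin_{n+1}$, whose fibre product $P\leq G\times G$ is not of type $\FP_{n+1}$.
\end{cor}

\begin{proof}
Take $Q=Q_n$. We argue as in \cite[Section 5]{Kuc14}, using integral homology. In the Lyndon--Hochschild--Serre spectral sequence of $\ses NGQ$, the terms $E^2_{ij}$ with $i\leq n+1$ and $j\leq n$ are finitely generated, and so is $H_{n+2}(G)$. But $E^2_{n+2,0}$ is not. So the differential from $E^{n+2}_{n+2,0}$ to $E^{n+2}_{0,n+1}$ has an image which is not finitely generated. Hence the group of coinvariants $H_{n+1}(N)_Q$ is not finitely generated.

This group is also the term $E^2_{0,n+1}$ for the extension $\ses NPG$. There, every differential arriving at this position has a finitely generated source. So $H_{n+1}(P)$ is not finitely generated.
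\end{proof}

\subsection{Subgroups of hyperbolic groups}

\begin{cor}\label{cor:exotic}
For every $n\geq1$, some special hyperbolic group has a subgroup of type $\Fin_n$ which is not of type $\FP_{n+1}$, and some special hyperbolic group has a subgroup of type $\FP_n$ which is not finitely presented.
\end{cor}

\begin{proof}
For the first statement take $Q=Q_n$. We have just seen that $H_{n+1}(N)$ is not finitely generated.

For the second, let $Q$ be a right-angled Artin group with a subgroup $S$ of type $\FP$ which is not finitely presented \cite{BB}. The preimage of $S$ in $G$ is an extension of groups of type $\FP_n$, so it is of type $\FP_n$. It is not finitely presented, because $N$ is finitely generated and $S$ is not finitely presented.
\end{proof}

\begin{cor}\label{cor:decision}
For every $n\geq1$, some special hyperbolic group $G$ has a normal subgroup of type $\Fin_n$ with unsolvable conjugacy problem and unsolvable membership problem in $G$.
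\end{cor}

\begin{proof}
Let $Q$ be a group with a finite classifying space and unsolvable word problem \cite{CM}. Deciding membership in $N$ would solve the word problem in $Q$.

For conjugacy we follow \cite{BBMS}. As $Q$ is not hyperbolic, there is a non-trivial element $a\in N$. Its centraliser in $G$ is cyclic, and it lies in $N$ because $Q$ is torsion-free. So, for $g\in G$, the element $gag^{-1}$ is conjugate to $a$ in $N$ if and only if $g\in N$. From a word for $g$ we can compute a word for $gag^{-1}$ in the generators of $N$, using the finite table of conjugates of these generators by the generators of $G$ and their inverses. So a solution to the conjugacy problem in $N$ would decide membership in $N$.
\end{proof}

\begin{cor}\label{cor:profinite}
For every $n\geq1$, some special hyperbolic group $G$ has a non-hyperbolic subgroup $N$ of type $\Fin_n$ such that the inclusion induces an isomorphism $\widehat N\to\widehat G$. In particular, hyperbolicity is not a profinite invariant of residually finite groups of type $\Fin_n$.
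\end{cor}

\begin{proof}
Let $Q$ be Higman's group \cite{Higman}. It has no non-trivial finite quotients and contains a Baumslag--Solitar group $\mathrm{BS}(1,2)$. It is acyclic and has a finite classifying space \cite{DV}.

We argue as in \cite{BG}. The map $\widehat N\to\widehat G$ is onto because $Q$ has no non-trivial finite quotients. For injectivity, let $N_0$ be a characteristic subgroup of finite index in $N$; such subgroups are cofinal since $N$ is finitely generated. The centraliser of $N/N_0$ in $G/N_0$ has finite index, so it maps onto $Q$. It is a central extension of $Q$, and it splits because $H_1(Q)=H_2(Q)=0$. Hence $G/N_0\cong(N/N_0)\times Q$, and the map $N\to N/N_0$ extends to $G$.

Finally, $Q$ is not hyperbolic, so $N$ is non-trivial and $G$ is non-elementary. As $G$ is torsion-free, $N$ is then not virtually cyclic. If $N$ were hyperbolic, then $Q$ would be hyperbolic by Mosher's theorem \cite{Mosher}.
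\end{proof}

\end{document}
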